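\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Hq{\mathbb H}
\def\jj{\mathbf j}
\def\mm{\mathfrak m}
\def\pp{\mathsf p}
\def\var{\varepsilon}
\def\db{\bar\partial}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The optimal blow up rate for DS on the torus]{Mass quantization and the optimal blow up rate for the Davey-Stewartson system on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite time blow up for the focusing Davey-Stewartson II system on the two dimensional torus, for arbitrary smooth data. We prove that blow up occurs at finitely many points, and that each of them receives an integer multiple $N$ of the mass of the lump. If $n$ is the largest integer with $n(2n+1)\le N$, the $H^s$ norm is at least $c\,(T-t)^{-s(n+1)/(2n+1)}$. For every $n$ we construct a smooth solution with exactly this rate. The known lower bound $(T-t)^{-s/2}$ therefore has the optimal exponent, although no smooth solution attains it.
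\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the formation of singularities for the focusing Davey-Stewartson II system on $T^2=\R^2/2\pi\Z^2$:
\begin{equation}\label{ds}
\left\{
\begin{array}{rcl}
i\partial_t u-\partial_x^2u+\partial_y^2u&=&-|u|^2u+2u\,\partial_x\phi,\\
(\partial_x^2+\partial_y^2)\phi&=&\partial_x|u|^2.
\end{array}
\right.
\end{equation}
Here $u$ is complex valued and $\phi$ is real valued. The mass $\|u\|_{L^2}^2$ is conserved and is critical for the scaling. The system is completely integrable. Its linear part is hyperbolic, so the energy has no sign and the variational theory of blow up for the nonlinear Schr\"odinger equation (NLS) does not apply.

The local theory on $\R^2$ goes back to Ghidaglia and Saut \cite{GS}. On the torus, Godet \cite{God} proved local well-posedness in $H^s$ for $s>1/2$, and showed that a solution with finite maximal time $T$ satisfies
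\begin{equation}\label{godet}
\|u(t)\|_{H^s(T^2)}\ge \frac{c}{(T-t)^{s/2}}.
\end{equation}
Liu and Zheng \cite{LZ} recently extended local well-posedness to $s>0$. The bound (\ref{godet}) corresponds to concentration at the self-similar scale $\sqrt{T-t}$. By contrast, the explicit solution of Ozawa \cite{Oza} on $\R^2$ concentrates the lump
\[
\frac{\sqrt8}{1+x^2+y^2},\qquad\text{whose mass is } 8\pi,
\]
at the much smaller scale $T-t$. Its $H^s$ norms, $0<s<1$, are of size $(T-t)^{-s}$. So there is a factor two between the exponent in the general bound and the exponent in the basic example.

\medskip

Most of what has been learnt since comes from examples and from numerics. Singular solutions were found by Ohta and Yang \cite{OY} on a constant background, by Taimanov \cite{Tai2} through the Moutard transformation, and by Coppini, Grinevich and Santini \cite{CGS} in the doubly periodic case. In the examples of \cite{Tai2,Hua}, the mass drops by a multiple of the mass of the lump at the singular time. Klein and Stoilov \cite{KS} conjectured on numerical grounds that, for smooth data on $\R^2$ with a single global maximum, blow up always has the scale $T-t$ and the profile of the lump. For a class of analytic decaying data on $\R^2$, Lakshtanov and Vainberg \cite{LV} continued the solution outside a real analytic set. To our knowledge, for a general solution, neither the finiteness of the blow up set, nor the quantization of the mass, nor any improvement of (\ref{godet}) was known, and it was not known whether the exponent $s/2$ is optimal.

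\medskip

We answer these questions for all smooth solutions on the torus, with no assumption of size, symmetry or genericity. We first show that every singularity is locally a Darboux transform of finite rank of a regular solution. This gives the quantization of the mass, and a lower bound on the rate that depends on the number of quanta. We then construct solutions which attain this bound. They concentrate at the scales
\[
T-t,\quad (T-t)^{2/3},\quad (T-t)^{3/5},\quad (T-t)^{4/7},\ \dots,
\]
whose exponents start at Ozawa's value and decrease to the self-similar one.

\begin{rem}
Eliminating $\phi$ turns the right hand side of (\ref{ds}) into $-|u|^2u+E(|u|^2)u$, where $E$ has symbol $2\xi_1^2/|\xi|^2$. The nonlocal equation displayed in \cite{God} has the opposite sign in front of $E$, but the proof given there covers both signs. Our results concern the system (\ref{ds}) and use its integrability.
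\end{rem}

\section{Statement of the results and remarks}

We write $z=x+iy$ and
\[
\sigma_n=\frac{n+1}{2n+1},\qquad n=0,1,2,\dots
\]

\begin{thm}\label{thm1}
Let $u_0\in C^\infty(T^2)$, and assume that the corresponding solution $u$ of (\ref{ds}) has a finite maximal time $T$.

\smallskip
\noindent 1) There exist points $z_1,\dots,z_J\in T^2$ with $J\ge1$, positive integers $N_1,\dots,N_J$ and $u^*\in L^\infty(T^2)$ such that, as $t\to T$, $u(t)\to u^*$ in $C^\infty_{\rm loc}(T^2\setminus\{z_1,\dots,z_J\})$ and
\begin{equation}\label{quant}
|u(t)|^2\rightharpoonup|u^*|^2+8\pi\sum_{j=1}^JN_j\,\delta_{z_j}
\end{equation}
as measures. For some $C$, the solution is bounded outside the regions $|z-z_j|\le C\sqrt{T-t}$.

\smallskip
\noindent 2) Let $n\ge0$ be the largest integer such that $n(2n+1)\le\min_jN_j$. For every $s>0$ there exists $c>0$ such that
\begin{equation}\label{rate}
\|u(t)\|_{H^s(T^2)}\ge\frac{c}{(T-t)^{s\sigma_n}},\qquad 0\le t<T.
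\end{equation}

\smallskip
\noindent 3) The function $u$ extends to a smooth solution of (\ref{ds}) on the complement of a closed subset of $\R\times T^2$ which has finitely many points at each time.
\end{thm}

\begin{thm}\label{thm2}
For every integer $n\ge0$, there exists a smooth solution of (\ref{ds}) on $T^2$ which blows up at a finite time $T$ at the single point $z_1=0$, with $N_1=\max(1,n(2n+1))$, and which satisfies, for all $s>0$,
\[
\frac{c_s}{(T-t)^{s\sigma_n}}\le\|u(t)\|_{H^s(T^2)}\le\frac{C_s}{(T-t)^{s\sigma_n}},\qquad 0\le t<T.
\]
With $\lambda=(T-t)^{\sigma_n}$, the functions $\lambda u(t,\lambda\,\cdot)$ converge locally uniformly to a smooth rational function of $(x,y)$ with mass $8\pi N_1$.
\end{thm}

We make a few comments before the proofs. Since $\sigma_n\to1/2$, the exponent in (\ref{godet}) cannot be increased, for any $s$, even for smooth data. Since $\sigma_n>1/2$, no smooth solution blows up at the self-similar rate, or at the log-log rate of the mass critical NLS. By (\ref{quant}) we have $8\pi\sum N_j\le\|u_0\|_{L^2}^2$, so the gain over (\ref{godet}) is bounded below in terms of the mass alone. For instance, a smooth solution of mass less than $24\pi$ which blows up does so at least as fast as Ozawa's. For the mass critical NLS, quantization of the mass was conjectured by Merle and Rapha\"el \cite{MR}, who proved it near the ground state.

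The scale $(T-t)^{2/3}$ can be seen on a short formula on $\R^2$. Let
\[
q(t,z)=\frac{24\,|z|^2\,(12t^2+4itz^2-z^4)}{64\,|z|^6+9\,|z^4+4itz^2+4t^2|^2}.
\]
By Lemma~\ref{darboux} below, applied with $M=0$, $\Psi=z+(z^2/2+it)\jj$ and $\Phi=z$, the function $\sqrt8\,\bar q(2t,z)$ solves (\ref{ds}). It belongs to every $H^s(\R^2)$ for $t<0$, and it concentrates a ring shaped profile of mass $24\pi$ at the scale $|t|^{2/3}$. Hence the conjecture of \cite{KS} fails if its assumption of a single maximum is removed.

Theorem~\ref{thm1} is proved for $C^\infty$ data only. The periodic solutions of Theorem~\ref{thm2} have a large total mass, and we make no claim about their stability.

\section{Proof of the results}

\textbf{Strategy of the proof.} Step 1 recalls the binary Darboux transformation. It produces a new solution from a matrix $\Omega(t,z)$, with singularities where $\Omega$ is not invertible. In Step 2 we analyse these singularities; this is where the integer $N$ and the exponent $\sigma_n$ appear. In Step 3 we attach spectral data to an arbitrary smooth periodic initial datum. In Step 4 we use them to write the solution in terms of a linear Fredholm problem which depends smoothly on $(t,z)\in\R\times\C$. Where this problem is not invertible, a perturbation of finite rank makes it so, and this exhibits the solution as a Darboux transform. Theorem~\ref{thm1} follows in Step 5. In Step 6 we obtain Theorem~\ref{thm2} by transforming a constant solution.

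Several tools come from the theory of integrable systems. They are the Darboux transformation \cite{MS,Tai2}, the perturbative description of spectral curves \cite{Kri,Sch,Tai1}, the Cauchy kernel of Grinevich and Orlov \cite{GO}, the dressing method \cite{ZM}, and the Grassmannian of Segal and Wilson \cite{SW}. A quantized loss of mass for limits of isospectral Dirac potentials is discussed in \cite{Sch}. We prove the versions that we need.

\medskip

\textbf{Notations.} We set $\partial=\frac12(\partial_x-i\partial_y)$ and $\db=\frac12(\partial_x+i\partial_y)$, and $\langle f\rangle$ is the mean of $f$ over $T^2$. The quaternions are $\Hq=\C\oplus\C\jj$, with $\jj^2=-1$ and $\jj c=\bar c\,\jj$ for $c\in\C$. The complex part of $p=a+b\jj$ is $p_\C=a$. Representing $a+b\jj$ by $\left(\begin{smallmatrix}a&b\\-\bar b&\bar a\end{smallmatrix}\right)$ turns a $d\times d$ quaternionic matrix $\Omega$ into a $2d\times2d$ complex matrix. Its determinant $\tau(\Omega)$ is nonnegative, and equals $|\det\Omega|^2$ if the entries of $\Omega$ are complex.

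A \emph{potential} is a smooth function $M=a+q\jj$ on an open subset of $\R\times\C$ such that
\begin{equation}\label{pot}
\db a=-|q|^2,\qquad iq_t+(\partial^2+\db^2)q=4\re(\partial a)\,q.
\end{equation}
If $q$ and $a+\mm\bar z$ are periodic in $z$ for some real constant $\mm$, then
\begin{equation}\label{utoq}
u(t,z)=\sqrt8\,e^{8i\mm t}\,\bar q(2t,z),\qquad \phi(t,z)=-4\re\big(a(2t,z)+\mm\bar z\big)
\end{equation}
is a periodic solution of (\ref{ds}). Indeed, the first equation in (\ref{pot}) gives $\Delta\phi=\partial_x|u|^2$ and $-8\re\partial a=2\phi_x-|u|^2+8\mm$.

\medskip

\textbf{Step 1. Darboux transformations.} For any smooth $M=a+q\jj$, put
\[
U=Mi-iM=-2iq\jj,\qquad B=-iM_x-M_y,
\]
and consider the following linear systems for $\Hq$-valued functions:
\begin{align}
\Psi_y&=i\Psi_x+U\Psi,&\Psi_t&=i\Psi_{xx}+U\Psi_x+B\Psi,\label{lax}\\
\Phi_y&=\Phi_xi-\Phi U,&\Phi_t&=-\Phi_{xx}i+(\Phi U)_x-\Phi B.\label{laxs}
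\end{align}
They are exchanged by reversing time and transposing all the quaternions, viewed as $2\times2$ matrices. Note that $iU=-Ui$ and $iB-Bi=iU_x+U_y$. Cross differentiation in (\ref{lax}) gives $Z\Psi=0$, where
\[
Z=U_t-B_y+iB_x-iU_{xx}-UU_x+UB-BU.
\]
If $\db a=-|q|^2$, substituting $B=-2i\partial a+\partial U$ yields
\begin{equation}\label{Z}
Z=-2\big(iq_t+(\partial^2+\db^2)q-4\re(\partial a)q\big)\jj.
\end{equation}
Next, consider the one form
\[
\omega(\Phi,\Psi)=\Phi\Psi\,dx+\Phi i\Psi\,dy+(\Phi i\Psi_x-\Phi_xi\Psi+\Phi U\Psi)\,dt.
\]
Direct differentiation shows that it is closed when (\ref{lax}) and (\ref{laxs}) hold. If only (\ref{lax}) is known, the $dy\wedge dx$ and $dt\wedge dx$ components of $d\omega$ are
\begin{equation}\label{domega}
(\Phi_y-\Phi_xi+\Phi U)\Psi\qquad\text{and}\qquad(\Phi_t+\Phi_{xx}i-(\Phi U)_x+\Phi B)\Psi.
\end{equation}

A \emph{triple} of size $d$ over a potential $M$ consists of a row $\Psi$ of $d$ solutions of (\ref{lax}), a column $\Phi$ of $d$ solutions of (\ref{laxs}), and a $d\times d$ matrix $\Omega$ with $d\Omega=\omega(\Phi,\Psi)$.

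\begin{lem}\label{darboux}
On the set where $\Omega$ is invertible, let $p=\Psi\Omega^{-1}\Phi$. Then $M^\#=M-p=a^\#+q^\#\jj$ is a potential, $(\Psi\Omega^{-1},\Omega^{-1}\Phi,-\Omega^{-1})$ is a triple over $M^\#$, and
\begin{equation}\label{mass}
p_\C=\partial\log\tau(\Omega),\qquad |q^\#|^2=|q|^2+\db p_\C.
\end{equation}
\end{lem}

\begin{proof}
Put $A=\Psi\Omega^{-1}$ and $A'=\Omega^{-1}\Phi$. We have $U^\#=U-pi+ip$ and $B^\#=B+ip_x+p_y$. Differentiating $\Psi=A\Omega$ gives
\begin{align*}
\Psi_x\Omega^{-1}&=A_x+pA,&\Psi_{xx}\Omega^{-1}&=A_{xx}+pA_x+(p_x+A_x\Phi+p^2)A,\\
\Psi_y\Omega^{-1}&=A_y+piA,&\Psi_t\Omega^{-1}&=A_t+piA_x+(pip-A\Phi_xi+pU)A.
\end{align*}
The left column shows that $A_y=iA_x+U^\#A$. As $p=A\Phi$, it follows that
\begin{equation}\label{py}
p_y=iA_x\Phi+A\Phi_xi+U^\#p-pU.
\end{equation}
The right column and (\ref{py}) then give $A_t=iA_{xx}+U^\#A_x+B^\#A$. By transposition, $A'$ solves (\ref{laxs}) for $M^\#$. From $\Omega^{-1}\Phi_x=A'_x+A'p$ we get $\Omega^{-1}\Omega_t\Omega^{-1}=A'iA_x-A'_xiA+A'U^\#A$. The $x$ and $y$ derivatives of $-\Omega^{-1}$ are $A'A$ and $A'iA$.

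The $x$ and $y$ derivatives of $\log\tau(\Omega)$ are the traces of the $2\times2$ matrices $p$ and $pi$, which gives the first identity in (\ref{mass}). By (\ref{py}),
\[
-2i\db p_\C=(p_y-ip_x)_\C=(U^\#p-pU)_\C=2i(|q|^2-|q^\#|^2),
\]
which is the second. Thus $\db a^\#=-|q^\#|^2$. Finally $Z^\#A=0$, so $Z^\#=0$ wherever $A\ne0$, while $M^\#=M$ in the interior of $\{A=0\}$. By (\ref{Z}), $M^\#$ is a potential.
\end{proof}

We call $M^\#$ the Darboux transform of $M$. It does not change if $(\Psi,\Phi,\Omega)$ is replaced by $(\Psi G,G'\Phi,G'\Omega G)$ with $G,G'$ invertible.

\medskip

\textbf{Step 2. Singularities of a Darboux transform.} In this step, $(\Psi,\Phi,\Omega)$ is a triple of size $d\ge1$ near $(t,z)=(0,0)$, and we assume that
\begin{equation}\label{hyp}
\Omega(0,0)=0,\qquad \Omega(0,z)\text{ is invertible for some $z$ arbitrarily close to }0.
\end{equation}
We use Carleman's unique continuation theorem \cite{Car} (see also \cite[Section 2.3]{McS}): a smooth $\C^2$-valued function $v$ on a disc which satisfies $|\db v|\le C|v|$ and vanishes to infinite order at a point is identically zero. It applies at each fixed time to the first equations in (\ref{lax}) and (\ref{laxs}). Let
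\[
\var=|z|+|t|^{1/2},\qquad h_b(t,z)=e^{it\partial^2}\frac{z^b}{b!}.
\]

\begin{lem}\label{local}
There exist an integer $N\ge1$ and a constant $C_0$ with the following properties. In the region $|z|\ge C_0|t|^{1/2}$, for small $\var>0$, the matrix $\Omega$ is invertible and $q^\#$ is bounded. Moreover
\begin{equation}\label{atom}
a^\#(0,z)=-\frac Nz+O(1).
\end{equation}
If $\Omega$ is invertible near the origin for $t<0$, then $\int_{|z|\le C_0|t|^{1/2}}|q^\#|^2\to\pi N$ as $t\to0^-$.
\end{lem}

\begin{proof}
If $\Psi(0,\cdot)e$ vanished near $0$ for some nonzero $e\in\Hq^d$, so would $\Omega(0,\cdot)e$, contrary to (\ref{hyp}). By unique continuation, each $\Psi(0,\cdot)e$ therefore vanishes to a finite order at $0$. Give weight $1$ to $x,y$ and weight $2$ to $t$. The part of lowest weight in the Taylor series of $\Psi e$ solves (\ref{lax}) with $U=B=0$. Hence it equals $h_bc$ for some $b\ge0$ and $c\in\Hq$. The same argument applies to $\Phi$. After Gaussian elimination we may assume that
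\[
\Psi_m=h_{b_m}(t,z)+O(\var^{b_m+1}),\qquad\Phi_l=h_{a_l}(-t,z)+O(\var^{a_l+1}),
\]
with $b_1<\dots<b_d$ and $a_1<\dots<a_d$. The leading terms define a triple $(\Psi^0,\Phi^0,\Omega^0)$ over the zero potential, with $\Omega^0(0,0)=0$. The entry $\Omega^0_{lm}$ is a \emph{complex} polynomial in $(t,z)$, homogeneous of weight $a_l+b_m+1$, and
\begin{equation}\label{taylor}
\Omega_{lm}=\Omega^0_{lm}+O(\var^{a_l+b_m+2}),\qquad\Omega^0_{lm}(0,z)=\frac{z^{a_l+b_m+1}}{a_l!\,b_m!\,(a_l+b_m+1)}.
\end{equation}
By Cauchy's determinant formula, the homogeneous polynomial $P=\det\Omega^0$ satisfies
\begin{equation}\label{N}
P(0,z)=cz^N,\qquad c\ne0,\qquad N=\sum_{l=1}^d(a_l+b_l+1).
\end{equation}
Choose $C_0$ such that $|P|\ge c'\var^N$ for $|z|\ge C_0|t|^{1/2}$. In any region where such a lower bound holds, we divide the rows of $\Omega$ by $\var^{a_l+1/2}$ and its columns by $\var^{b_m+1/2}$. We find that $\Omega$ is invertible for small $\var$, and that
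\begin{equation}\label{pP}
p=\Psi^0(\Omega^0)^{-1}\Phi^0+O(1)=\frac{\partial P}{P}+O(1).
\end{equation}
The main term is complex, so $q^\#$ is bounded, and (\ref{atom}) follows from (\ref{N}). By (\ref{mass}) and Stokes' formula, the integral in the statement equals $\frac1{2i}\oint p_\C\,dz+o(1)=\pi N+o(1)$.
\end{proof}

The rate is governed by the multiple roots of $P$. The next lemma is a form of the fact that colliding poles of rational solutions come in triangular numbers \cite{AMM,DG}. We also need the corank.

\begin{lem}\label{stair}
Let $\zeta_0$ be a root of $P(-1,\cdot)$ of multiplicity $N'$, and let $d'$ be the corank of the complex matrix $\Omega^0(-1,\zeta_0)$. Then $N'=d'(2d'-1)$ or $N'=d'(2d'+1)$.
\end{lem}

\begin{proof}
By homogeneity, the multiplicity and the corank are constant along the curve $z(t)=\zeta_0\sqrt{-t}$. We work near $(-1,\zeta_0)$. After permuting rows and columns, the upper left block of $\Omega^0$ of size $d-d'$ is invertible. Its Schur complement $\Omega'$ vanishes on the curve, and $\det\Omega'(t,\cdot)$ has a zero of order $N'$ at $z(t)$.

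The matrix $\Omega'$ belongs to a triple $(\Psi',\Phi',\Omega')$. To see this, add the identity $I$ to the lower right block of $\Omega^0$, apply Lemma~\ref{darboux}, and keep the last $d'$ indices. This gives a triple with matrix $-(\Omega'+I)^{-1}$. Apply Lemma~\ref{darboux} again and subtract $I$. All the functions obtained, including the potential, are complex valued and holomorphic in $z$. In particular $U=0$.

Let $\mathsf A$ and $\mathsf B$ be the sets of vanishing orders at $z(t)$ of the nonzero complex combinations of the components of $\Phi'(t,\cdot)$ and of $\Psi'(t,\cdot)$. As in (\ref{N}), each has $d'$ elements and
\[
N'=d'+\sum_{a\in\mathsf A}a+\sum_{b\in\mathsf B}b.
\]
These sets are determined by the ranks of finitely many matrices of derivatives, and we restrict $t$ to an interval where the ranks are constant. For $b\in\mathsf B$ there is then a smooth vector $e(t)$ such that $f=\Psi'e(t)=(z-z(t))^b+\cdots$. If $b\ge2$, then (\ref{lax}) gives
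\[
\Psi'\dot e=f_t-if_{zz}-Bf=-ib(b-1)(z-z(t))^{b-2}+\cdots,
\]
so $b-2\in\mathsf B$. The same holds for $\mathsf A$. In particular both sets meet $\{0,1\}$.

Differentiating $\Omega'(t,z(t))=0$ gives
\[
\dot z\,\Phi'\Psi'+i(\Phi'\Psi'_z-\Phi'_z\Psi')=0\quad\text{at }z(t).
\]
This is impossible if one of the two sets contains $0$ and the other contains $1$. Hence $\mathsf A=\mathsf B=\{0,2,\dots,2d'-2\}$ or $\mathsf A=\mathsf B=\{1,3,\dots,2d'-1\}$, and the lemma follows.
\end{proof}

\begin{pro}\label{lower}
Assume that $\Omega$ is invertible near the origin for $t<0$. Let $n$ be the largest integer with $n(2n+1)\le N$, and let $\zeta_0$ be a root of $P(-1,\cdot)$. For $0<s<1$ and small $t<0$,
\[
\int_{|z|\le C_0|t|^{1/2}}\frac{|q^\#(t,z)|^2}{\big|z-\zeta_0|t|^{1/2}\big|^{2s}}\,dx\,dy\ge c\,|t|^{-2s\sigma_n}.
\]
\end{pro}

\begin{proof}
By Lemma~\ref{stair}, $N'/d'=2n'+1$ with $n'=d'-1$ or $n'=d'$. In both cases $n'(2n'+1)\le N'\le N$. Therefore
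\begin{equation}\label{ratio}
N'/d'\le2n+1.
\end{equation}
Write $t=-\eta^2$ and set
\[
q_\eta(\zeta)=\eta\,q^\#(t,\eta\zeta),\qquad\tau_\eta(\zeta)=\eta^{-2N}\tau\big(\Omega(t,\eta\zeta)\big)>0.
\]
By (\ref{taylor}), $\tau_\eta=\tau(\Omega^0(-1,\zeta)+O(\eta))$ locally uniformly in $\zeta$. Let $\mathcal B$ be a small fixed disc with center $\zeta_0$ and radius $\delta<1$. Then $\log\tau_\eta=O(1)$ on $\partial\mathcal B$, whereas $\tau_\eta(\zeta_0)\le C\eta^{2d'}$. By (\ref{mass}) and (\ref{pP}),
\[
\Delta\log\tau_\eta=4|q_\eta|^2+O(\eta^2),\qquad\int_{\mathcal B}|q_\eta|^2=\pi N'+O(\eta).
\]
Green's formula for $\log\tau_\eta(\zeta_0)$ now gives
\[
\frac2\pi\int_{\mathcal B}|q_\eta|^2\log\frac{\delta}{|\zeta-\zeta_0|}\ge2d'\log\frac1\eta-C.
\]
So the mean of $-\log|\zeta-\zeta_0|$, for the probability measure on $\mathcal B$ proportional to $|q_\eta|^2$, is at least $(d'/N')\log(1/\eta)-C$. By Jensen's inequality,
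\[
\int_{\mathcal B}|\zeta-\zeta_0|^{-2s}|q_\eta|^2\ge c\,\eta^{-2sd'/N'}.
\]
Returning to the variable $z$ multiplies this by $\eta^{-2s}$, and we conclude with (\ref{ratio}).
\end{proof}

\textbf{Step 3. Spectral data.} Fix $q_0\in C^\infty(T^2)$ and put $\mm=\langle|q_0|^2\rangle$. We consider the Dirac system and its adjoint, for $\C^2$-valued functions:
\begin{equation}\label{dirac}
\db\psi_1=q_0\psi_2,\quad\partial\psi_2=-\bar q_0\psi_1;\qquad\quad
\db\varphi_1=-\bar q_0\varphi_2,\quad\partial\varphi_2=q_0\varphi_1.
\end{equation}
For solutions, the form $\varphi_1\psi_1\,dz+\varphi_2\psi_2\,d\bar z$ is closed. A function $e^{\beta z+\alpha\bar z}m$, with $m$ periodic, solves the first system if and only if $m$ is in the kernel of
\[
D_{\alpha,\beta}=\begin{pmatrix}\db+\alpha&-q_0\\ \bar q_0&\partial+\beta\end{pmatrix}.
\]
On $T^2$, both $\partial$ and $\db$ have the spectrum $\Lambda=\frac12\Z[i]$. For $\nu\in\Lambda$ with $|\nu|\ge10$, let $\rho_\nu=\log|\nu|/|\nu|$. Let $O$ be the set $\{|k|>L_0\}$ with the discs $|k-\nu|\le\rho_\nu/8$ removed, where $L_0$ is large. A function of $k\in O$ with values in $\C$ or $C^\infty(T^2)$ is said to \emph{have an expansion} if, for every $l$, it equals a polynomial in $1/k$ up to an error which is $O(|k|^{-l})$ in every $H^s$.

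\begin{lem}\label{bloch}
Let $L_0$ be large and $k\in O$. Then $D_{\alpha,k}$ is invertible if $\dist(\alpha,\Lambda)\ge1/16$. In the disc $|\alpha|\le1/4$, it is invertible except at one point $\alpha(k)$. The systems (\ref{dirac}) have solutions
\[
\psi=e^{kz+\alpha(k)\bar z}m,\qquad\varphi=e^{-kz-\alpha(k)\bar z}m^*,\qquad\langle m_1^*m_1\rangle=1,
\]
where $m,m^*$ are periodic. The functions $\alpha,m,m^*$ are holomorphic in $O$ and have expansions, with
\begin{equation}\label{first}
m,\,m^*=(1,0)+O(k^{-1}),\qquad m_2=-\frac{\bar q_0}k+O(k^{-2}),\qquad\alpha=-\frac{\mm}{k}+O(k^{-2}).
\end{equation}
At $\alpha(k)$, the inverse $D_{\alpha,k}^{-1}$ has a simple pole with residue $f\mapsto\langle m_1^*f_1-m_2^*f_2\rangle\,m$.
\end{lem}

\begin{proof}
For $\nu\in\Lambda$ we have $|k+\nu|\ge c\log|k|/|k|$, and $|k+\nu|\ge|k|/2$ if $|\nu|\le|k|/2$. Hence
\begin{equation}\label{res}
\|(\partial+k)^{-1}\|_{H^{s+1}\to H^s}\le\frac C{\log|k|},\qquad\|(\partial+k)^{-1}\|_{H^{s+2}\to H^s}\le\frac C{|k|}.
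\end{equation}
Eliminating the second component reduces $D_{\alpha,k}$ to $\db+\alpha-T_k$, where $T_k=-q_0(\partial+k)^{-1}\bar q_0$ is small from $H^1$ to $L^2$. This gives the first claim.

Let $|\alpha|\le1/4$, and let $\Pi_0$ be the projection on functions of mean zero. The compression of $\db+\alpha-T_k$ to these functions is invertible, so the equation
\[
m_1=1+(\db+\alpha)^{-1}\Pi_0T_km_1
\]
has a unique solution. It is bounded in each $H^s$ uniformly in $\alpha$ and $k$. This follows from a Neumann series when $|k|$ is large in terms of $s$, and from elliptic regularity otherwise. The remaining Schur complement is the scalar $\alpha-\langle T_km_1\rangle=\alpha+O(1/k)$. By Rouch\'e's theorem it has exactly one zero, which is simple. So the inverse has a simple pole with a residue of rank one.

At this zero,
\[
m_2=-(\partial+k)^{-1}(\bar q_0m_1),\qquad\alpha=\langle q_0m_2\rangle,\qquad m_1=1+(\db+\alpha)^{-1}\Pi_0(q_0m_2).
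\]
We use (\ref{res}) and the identity $(\partial+k)^{-1}=\sum_{e<l}(-\partial)^ek^{-e-1}+(-\partial/k)^l(\partial+k)^{-1}$. They show that an expansion of $m_1$ to some order gives expansions of $m_2$, $\alpha$ and $m_1$ to the next order. The adjoint system is treated in the same way. It has the same zero $\alpha(k)$ because $D_{\alpha,k}$ has index $0$, and we normalize $m^*$ by dividing by $\langle m_1^*m_1\rangle$. The vector $(m_1^*,-m_2^*)$ spans the kernel of the transpose of $D_{\alpha(k),k}$. The constant in the residue is fixed by $D_{\alpha,k}m=(\alpha-\alpha(k))(m_1,0)$.
\end{proof}

From now on, $k$ varies in two copies $\C_+$ and $\C_-$ of the plane, called sheets. Functions $F=(F^+,F^-)$ on their union form a left $\Hq$-vector space, with
\[
(\jj F)^+(k)=-\overline{F^-(\bar k)},\qquad(\jj F)^-(k)=\overline{F^+(\bar k)}.
\]
We place the solutions of Lemma~\ref{bloch} on $\C_+$ and extend them to $O\subset\C_-$ by requiring $\psi_2=\jj\psi_1$ and $\varphi_2=\jj\varphi_1$. The extensions solve (\ref{dirac}). They are described by Lemma~\ref{bloch} with the roles of $\alpha$ and $\beta$, and of the two components, exchanged: now $\alpha=k$ and $\beta=\beta(k):=\overline{\alpha(\bar k)}$. The residue of $D_{k,\beta}^{-1}$ at $\beta(k)$ is $f\mapsto-\langle m_1^*f_1-m_2^*f_2\rangle m$. For $\gamma\in2\pi\Z[i]$,
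\[
\psi(k;z+\gamma)=w_\gamma(k)\psi(k;z),\qquad\varphi(k;z+\gamma)=w_\gamma(k)^{-1}\varphi(k;z),
\]
where $w_\gamma=e^{k\gamma+\alpha(k)\bar\gamma}$ on $\C_+$ and $w_\gamma=e^{k\bar\gamma+\beta(k)\gamma}$ on $\C_-$.

Let $L\in\frac14+\frac12\N$ be much larger than $L_0$, and let $Q$ be the square $(-L,L)^2$. The contour $\Gamma_0$ consists of a copy of $\partial Q$ on each sheet. For $\nu\in\Lambda\setminus Q$, the contour $\Gamma_\nu$ consists of the circles $|k-\nu|=\rho_\nu$ in $\C_+$ and $|k-\bar\nu|=\rho_\nu$ in $\C_-$. All curves are oriented counterclockwise, and $\Gamma=\bigcup\Gamma_\nu$.

\begin{lem}\label{bilinear}
For all $\nu$, all $z,z'\in\C$ and $a,b\in\{1,2\}$, we have $\oint_{\Gamma_\nu}\psi_a(k;z)\varphi_b(k;z')\,dk=0$.
\end{lem}

\begin{proof}
Let $f,g\in C_c^\infty(\C,\C^2)$. Writing $[\,\cdot\,]_{\rm per}$ for periodization, set
\[
G(\alpha,\beta)=\int_\C g\cdot e^{\beta z+\alpha\bar z}D_{\alpha,\beta}^{-1}\big[e^{-\beta z-\alpha\bar z}f\big]_{\rm per}\,dx\,dy.
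\]
This function is holomorphic where $D_{\alpha,\beta}$ is invertible. It is invariant under the shifts $(\alpha,\beta)\mapsto(\alpha-\bar\nu,\beta+\nu)$, $\nu\in\Lambda$. Let $\Gamma_\nu^\pm$ be the two components of $\Gamma_\nu$, and put $\rho_0=1/16$. We claim that
\begin{equation}\label{tori}
\oint_{\beta\in\Gamma_\nu^+}\Big(\oint_{|\alpha|=\rho_\nu}G\,d\alpha\Big)d\beta=\oint_{\alpha\in\Gamma_\nu^-}\Big(\oint_{|\beta|=\rho_\nu}G\,d\beta\Big)d\alpha.
\end{equation}
For $\nu\ne0$, this is Fubini's theorem combined with the shift by $\nu$.

For $\nu=0$, apply Stokes' formula to the closed form $G\,d\alpha\wedge d\beta$ on the quotient, by the shifts, of
\[
\{(\alpha,\beta):\ \beta+\bar\alpha\in\partial Q,\ \dist(\alpha,\Lambda)\ge\rho_0,\ \dist(\beta,\Lambda)\ge\rho_0\}.
\]
This is a compact three dimensional manifold, on which $D_{\alpha,\beta}$ is invertible by Lemma~\ref{bloch}. Since $\dist(\partial Q,\Lambda)=1/4$, its boundary consists of two disjoint tori, $|\alpha|=\rho_0$ and $|\beta|=\rho_0$. Replacing $\beta+\bar\alpha$ by $\beta+s\bar\alpha$, respectively by $s\beta+\bar\alpha$, with $0\le s\le1$, deforms them to the tori in (\ref{tori}) within the domain of $G$. To fix the sign, orient the manifold by the area form in $\alpha$ and by $\partial Q$. The first torus then contributes the left hand side of (\ref{tori}). For the second there are three changes of sign: $\alpha\mapsto\beta$ reverses orientation when $\beta+\bar\alpha$ is fixed, $\alpha$ runs clockwise, and $d\alpha\wedge d\beta=-d\beta\wedge d\alpha$. This proves (\ref{tori}).

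As $|\alpha(k)|\le C/|k|<\rho_\nu$ on $\Gamma_\nu$, each inner integral in (\ref{tori}) is given by one residue. The residues on the two sheets have opposite signs. Therefore
\[
\oint_{\Gamma_\nu}\Big(\int g\cdot\psi\Big)\Big(\int\varphi_1f_1-\varphi_2f_2\Big)dk=0,
\]
and $f,g$ are arbitrary.
\end{proof}

Let $\mathcal Cf(k)=\frac1{2\pi i}\int f(k')(k'-k)^{-1}dk'$ be the Cauchy integral, taken on each sheet separately. It commutes with $\jj$. We have the Hardy decomposition $L^2(\Gamma_\nu)=H_\nu^{\inn}\oplus H_\nu^{\out}$, and the norm of the projection $\Pi$ on $H_\nu^{\inn}$ is bounded independently of $\nu$ and $L$. Define
\[
W_\nu=\Big\{f\in L^2(\Gamma_\nu):\ \oint_{\Gamma_\nu}f(k)\varphi_b(k;z)\,dk=0\text{ for all $z\in\C$ and }b=1,2\Big\}.
\]
This closed subspace is invariant under $\jj$ and under multiplication by every $w_\gamma$. By Lemma~\ref{bilinear} it contains the functions $\psi_a(\cdot\,;z)$.

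\begin{pro}\label{graph}
If $L$ is large, each $W_\nu$ is the graph of a compact $\Hq$-linear operator $R_\nu:H_\nu^{\inn}\to H_\nu^{\out}$. Moreover $\|R_\nu\|=O(|\nu|^{-l})$ as $\nu\to\infty$, for every $l$.
\end{pro}

\begin{proof}
We work in a collar of $\Gamma_\nu$. For $\nu=0$ it is the $1/8$-neighbourhood of $\Gamma_0$. Otherwise it consists of the two annuli with radii $\rho_\nu/2$ and $3\rho_\nu$. For $k\neq k'$ in the collar, we define a primitive $\mathcal K(k',k;z)$ of
\[
\varphi_1(k')\psi_1(k)\,dz+\varphi_2(k')\psi_2(k)\,d\bar z.
\]
For $k\in\C_+$, it is the product of the exponential factors of $\varphi(k')$ and $\psi(k)$ with
\begin{align*}
&\frac{\langle m_1^*(k')m_1(k)\rangle}{k-k'}+\big(\db+\alpha(k)-\alpha(k')\big)^{-1}\Pi_0\big(m_2^*(k')m_2(k)\big)&&\text{if }k'\in\C_+,\\
&\big(\partial+k-\beta(k')\big)^{-1}\big(m_1^*(k')m_1(k)\big)&&\text{if }k'\in\C_-.
\end{align*}
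In the second line, $k-\beta(k')\in O$ and $m_1^*(k')=O(1/k)$. For $k\in\C_-$ we use the symmetric formulas. By construction,
\begin{equation}\label{floquet}
\mathcal K(k',k;z+\gamma)=\frac{w_\gamma(k)}{w_\gamma(k')}\,\mathcal K(k',k;z).
\end{equation}
Let $e(k',k)$ be what remains of $\mathcal K(k',k;0)$ after subtracting $(k-k')^{-1}$ when $k$ and $k'$ are on the same sheet. Because of the normalization of $m^*$, the function $e$ is holomorphic, also on the diagonal. Lemma~\ref{bloch}, (\ref{res}) and Cauchy's estimates for divided differences show that $e=O(|k|^{-2})$. They also show that, for every $l$, $e$ is a polynomial in $1/k$ and $1/k'$ up to $O(|k|^{-l})$.

For $f\in L^2(\Gamma_\nu)$ and $k$ in the collar but not on $\Gamma_\nu$, put
\[
\mathcal Af(k)=-\frac1{2\pi i}\oint_{\Gamma_\nu}f(k')\mathcal K(k',k;0)\,dk'=\mathcal Cf(k)+\mathcal Ef(k).
\]
The operator $\mathcal E$ is compact on $L^2(\Gamma_\nu)$, with norm $O(1/L)$. The inner and outer boundary values of $\mathcal Af$ are $\mathcal Pf:=\Pi f+\mathcal Ef$ and $\mathcal Pf-f$. We claim that $\mathcal P$ is a projection onto $W_\nu$. Since $\log|w_{2\pi}|=2\pi\re k+O(1/k)$, the outer part of the collar contains, on each sheet, a nonempty open set on which $|w_{2\pi}|>\max_{\Gamma_\nu}|w_{2\pi}|$. Call $V$ the union of these two sets.

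Let $f\in W_\nu$. Then $\oint f(k')\mathcal K(k',k;z)\,dk'$ does not depend on $z$. For $k\in V$, take $z=-2\pi l$ and let $l\to\infty$. By (\ref{floquet}) the integral tends to $0$. Thus $\mathcal Af$ vanishes on $V$, hence on the outer part of the collar, and $\mathcal Pf=f$.

Now let $\Gamma'$ be a contour slightly inside $\Gamma_\nu$. By Lemma~\ref{bilinear}, for $k'$ outside $\Gamma'$, the integral $\oint_{\Gamma'}\mathcal K(k',k;z)\varphi_b(k;z')\,dk$ does not depend on $z$. Taking $z=2\pi l$ with $l\to\infty$, we see that it vanishes for $k'$ in a nonempty open subset of $V$ on each sheet. So it vanishes for all $k'$ in the collar outside $\Gamma'$. By Fubini's theorem, $\mathcal Pf\in W_\nu$ for every $f$. The claim is proved.

The projections $\mathcal P$ and $\Pi$ are close, so $\Pi:W_\nu\to H_\nu^{\inn}$ has an inverse, bounded uniformly in $\nu$. On $W_\nu$ we have $I-\Pi=(I-\Pi)\mathcal E$. Therefore $W_\nu$ is the graph of
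\[
R_\nu=(I-\Pi)\,\mathcal E\,(\Pi|_{W_\nu})^{-1}.
\]
For $\nu\ne0$, polynomials in $1/k$ belong to $H_\nu^{\inn}$, so $\|(I-\Pi)\mathcal E\|=O(|\nu|^{-l})$ for every $l$.
\end{proof}

\textbf{Step 4. A linear problem for all times.} Let $R=\bigoplus R_\nu$, and set
\[
\theta=kz+ik^2t\ \text{ on }\C_+,\qquad\theta=k\bar z-ik^2t\ \text{ on }\C_-.
\]
A function $h$ on $\Gamma$ is called rapidly decreasing if $\|h\|_{L^2(\Gamma_\nu)}=O(|\nu|^{-l})$ for all $l$. Given a pair of polynomials $\pp$, a \emph{solution at $(t,z)$ with principal part $\pp$} is a function $F$ such that
\begin{equation}\label{RH}
F=e^\theta(\pp-\mathcal Ch)\ \text{ with $h$ rapidly decreasing},\qquad F_{\out}-F_{\inn}=RF_{\inn}\ \text{ on }\Gamma.
\end{equation}
If $\pp=0$ we call $F$ a null solution. The problem is equivalent to
\[
(I+K)h=R^\theta\pp,\qquad\text{where}\quad R^\theta=e^{-\theta}Re^\theta,\quad K=R^\theta\mathcal C_{\inn}.
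\]
For $(t,z)$ in a compact set, the oscillation of $\re\theta$ on $\Gamma_\nu$ is $O(\log|\nu|)$, because $\re\theta$ takes the same value at the two centers. Hence the blocks of $R^\theta$, and their derivatives in $(t,z)$, have rapidly decreasing norms. Also $\mathcal C_{\inn}:L^2(\Gamma)\to H_\nu^{\inn}$ is bounded uniformly in $\nu$, since $\int_{\Gamma\setminus\Gamma_\nu}|k'-k|^{-2}|dk'|\le C$ for $k\in\Gamma_\nu$. So $K$ is a compact $\Hq$-linear operator on $L^2(\Gamma)$ with rapidly decreasing values, and it is smooth in $(t,z)\in\R\times\C$. Let $\Sigma$ be the closed set where $I+K$ is not invertible.

Along the squares $\partial(-L-l,L+l)^2$, $l\in\N$, the function $e^{-\theta}F$ has an asymptotic Laurent series. Its polynomial part is $\pp$ and its other coefficients are moments of $h$. We write each pair of coefficients $(c^+,c^-)$ as the quaternion $c^++c^-\jj$. Then $\Hq$ acts on the coefficients by left multiplication. Multiplication by $\theta_x$, $\theta_y$, $\theta_t$ becomes \emph{right} multiplication by $k$, $ki$, $k^2i$.

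We shall use the following remark. Suppose that $F$ is holomorphic in the exterior of $\Gamma$, with boundary values in the spaces $W_\nu$. Suppose also that $\|e^{-\theta}F\|_{L^2(\Gamma_\nu)}$ grows at most polynomially, and that $e^{-\theta}F$ tends to a constant $\pp$ along the squares. Then $F$ is the exterior part of a unique solution with principal part $\pp$. Indeed, we must take $F_{\inn}=\Pi F_{\out}$. The jump $h$ of $e^{-\theta}F$ is then rapidly decreasing, and $e^{-\theta}F+\mathcal Ch=\pp$ by Liouville's theorem. In particular, for constant principal parts,
\begin{equation}\label{shift}
F_{\out}\mapsto w_\gamma F_{\out}\ \text{ maps solutions at $(t,z)$ to solutions at $(t,z+\gamma)$}.
\end{equation}
Thus $\Sigma$ is periodic. Outside $\Sigma$, let $F$ be the solution with principal part $1$, and define $M=a+q\jj$ by
\[
e^{-\theta}F\sim1+\frac Mk+\frac{M'}{k^2}+\cdots.
\]
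By (\ref{shift}), $F_{\out}(t,z+\gamma)=w_\gamma F_{\out}(t,z)$. With (\ref{first}), this shows that $q$ and $a+\mm\bar z$ are periodic.

\begin{pro}\label{rep}
The function $M$ is a potential outside $\Sigma$. Near any $(t_0,z_0)\in\Sigma$, there are a smooth potential $\tilde M$ and a triple $(\Psi,\Phi,\Omega)$ over it, with $\Omega(t_0,z_0)=0$, such that $\Sigma$ is the set where $\Omega$ is not invertible and $M=\tilde M-\Psi\Omega^{-1}\Phi$.
\end{pro}

\begin{proof}
The jump condition in (\ref{RH}) does not involve $(t,z)$, so derivatives of $F$ are again solutions. Outside $\Sigma$, a solution is determined by its principal part. The principal part of $F_y-iF_x$ is $U$. Hence $F_y=iF_x+UF$, and the coefficient of $1/k$ in this identity reads
\begin{equation}\label{order1}
M'i-iM'+M_y-iM_x=UM.
\end{equation}
The complex part of (\ref{order1}) is $\db a=-|q|^2$. The principal part of $F_t-iF_{xx}-UF_x$ is $M'i-iM'-2iM_x-UM$, which equals $B$ by (\ref{order1}). So $F$ solves (\ref{lax}). Then $ZF=0$, so $Z=0$, and $M$ is a potential by (\ref{Z}).

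Let $d$ be the dimension over $\Hq$ of the space of null solutions at $(t_0,z_0)$. A null solution is determined by $F_{\inn}$. So there are bounded $\Hq$-linear functionals $\ell_1,\dots,\ell_d$ of $F_{\inn}$, involving finitely many $\Gamma_\nu$, which are coordinates on this space. By density, there are $f_1,\dots,f_d\in L^2(\Gamma)$, supported on finitely many $\Gamma_\nu$, such that the $e^{-\theta}f_l$ span a complement of the range of $I+K$ at $(t_0,z_0)$. Consider the modified jump condition
\[
F_{\out}-F_{\inn}=RF_{\inn}-\sum_l\ell_l(F)f_l+f.
\]
The corresponding operator on $h$ has index $0$ and is injective at $(t_0,z_0)$, so it is invertible nearby. Let $\tilde F$ be the solution with $f=0$ and principal part $1$. By the first paragraph, $\tilde F$ solves (\ref{lax}) for a potential $\tilde M$, which is smooth near $(t_0,z_0)$.

Let $\chi_l$ be the solution with $f=f_l$ and principal part $0$. Write the column of the $\chi_l$ as
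\[
e^{-\theta}\chi\sim\frac\Phi k+\frac{\Phi'}{k^2}+\cdots.
\]
The derivatives of $\chi$ solve the modified problem with $f=0$. Comparing principal parts gives $\chi_x=\Phi\tilde F$ and $\chi_y=\Phi i\tilde F$, and the first identity gives $\Phi'=\Phi\tilde M-\Phi_x$. The principal part of $\chi_t$ is $k\Phi i+\Phi'i$, which is also that of $\Phi i\tilde F_x-\Phi_xi\tilde F+\Phi\tilde U\tilde F$. Therefore
\begin{equation}\label{dchi}
d\chi=\omega(\Phi,\tilde F).
\end{equation}
By (\ref{domega}), $\Phi$ solves (\ref{laxs}). Setting $\Psi_m=\ell_m(\tilde F)$ and $\Omega_{lm}=\ell_m(\chi_l)-\delta_{lm}$, we obtain a triple over $\tilde M$.

The solutions of (\ref{RH}) with principal part $\pp\in\Hq$ are exactly the functions
\begin{equation}\label{reduc}
F=\pp\tilde F+c\chi,\qquad\text{where $c\in\Hq^d$ is a row with }\ \pp\Psi+c\,\Omega=0,
\end{equation}
and then $c_m=\ell_m(F)$. Taking $\pp=0$ gives the assertions about $\Omega$. Taking $\pp=1$ gives the formula for $M$.
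\end{proof}

It remains to verify the second condition in (\ref{hyp}). This is where periodicity is used in an essential way.

\begin{lem}\label{dense}
For every $t_0\in\R$, the set $\{z:(t_0,z)\in\Sigma\}$ has empty interior.
\end{lem}

\begin{proof}
We fix $t=t_0$ and argue by contradiction. Choose an interior point at which the dimension $d\ge1$ of the space of null solutions is minimal. The dimension is constant near this point, so $\Omega\equiv0$ there by (\ref{reduc}). Then $\Phi\Psi=\Omega_x=0$. Since $\Hq$ is a division ring, there is a disc on which $\Phi\equiv0$ or $\Psi\equiv0$.

\smallskip
\textbf{Case $\Phi\equiv0$.} For $z\in\C$, let $\mathcal N(z)$ be the space of functions $F(k)$ which are null solutions at all points near $z$. By (\ref{dchi}), $\chi$ is constant on our disc, so $\mathcal N\ne0$ there. We claim that $\mathcal N(z)$ is locally constant. It is zero near a point outside $\Sigma$. On a disc where Proposition~\ref{rep} applies, an element of $\mathcal N(z)$ equals $c\chi$ near $z$, with $c=\ell(F)$ constant and $c\,\Omega=0$. By (\ref{dchi}), $c\Phi=0$ near $z$, hence on the whole disc by unique continuation. Then $c\chi$ is constant and $c\,\Omega=0$ on the whole disc, which proves the claim.

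So $\mathcal N$ does not depend on $z$. It is nonzero and finite dimensional, and by (\ref{shift}) its exterior parts are stable under multiplication by $w_{2\pi}$. This multiplication has no eigenvector, because $w_{2\pi}$ is not constant on either sheet. This is a contradiction.

\smallskip
\textbf{Case $\Psi\equiv0$.} We pass to the dual problem. Extend $R_\nu$ by zero on $H_\nu^{\out}$, and let $R^T$ be the transpose of $R$ for the pairing $\oint fg\,dk$. The annihilator of $W_\nu$ is the graph of $-R_\nu^T$ over $H_\nu^{\inn}$, and it is invariant under $\jj$ and the $w_\gamma$. Hence everything proved so far in this step applies to the problem with $(-R^T,-\theta)$ in place of $(R,\theta)$.

Put $R'=e^\theta R^Te^{-\theta}$, so that $R'^2=0$. The transpose of $I+K$ is $I+(I-\mathcal C_{\inn})R'$. The operator $R'$ maps its kernel bijectively onto the kernel of
\[
I+R'(I-\mathcal C_{\inn})=(I+R')(I-R'\mathcal C_{\inn}).
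\]
Therefore the null solutions of the dual problem also form a space of dimension $d$ at each point of our disc.

Let $F^*$ be one of them. By (\ref{reduc}), the problem (\ref{RH}) has a solution $F$ with any prescribed constant principal part. We have $\oint_{\Gamma_\nu}F_{\out}F^*_{\out}\,dk=0$ for all $\nu$. Integrating $FF^*$ over large squares on both sheets, we deduce that the coefficient of $1/k$ in $e^\theta F^*$ is zero. In the representation of Proposition~\ref{rep} for the dual problem, we thus have $\Omega\equiv0$ and $\Phi\equiv0$ on a disc. This was excluded in the first case.
\end{proof}

\textbf{Step 5. Proof of Theorem~\ref{thm1}.} We apply Steps 3 and 4 to $q_0=\bar u_0/\sqrt8$. By Proposition~\ref{rep} and Lemma~\ref{dense}, condition (\ref{hyp}) holds at every point of $\Sigma$, after a translation. By Lemma~\ref{local}, at each time $\Sigma$ has finitely many points $z_j$ in $T^2$, with integers $N_j\ge1$, and $q$ is bounded in $z$. We integrate $\db(a+\mm\bar z)=\mm-|q|^2$ over the torus minus small discs and use (\ref{atom}). This gives, at every time,
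\begin{equation}\label{cons}
\int_{T^2}|q|^2+\pi\sum_jN_j=\int_{T^2}|q_0|^2.
\end{equation}

At $t=0$, the remark before (\ref{shift}) shows that $\psi_1(\cdot\,;z)$ is the exterior part of a solution with principal part $1$. On $\C_-$ we have $e^{-\theta}\psi_1=q_0/k+O(k^{-2})$ by (\ref{first}). So $q(0,\cdot)=q_0$ outside a finite set, and (\ref{cons}) shows that $\Sigma$ has no point at $t=0$.

Let $t_1\in(0,\infty]$ be the first positive time at which $\Sigma$ has a point. Formula (\ref{utoq}) defines a smooth solution of (\ref{ds}) on $[0,t_1/2)\times T^2$ with initial value $u_0$. It coincides with $u$ by uniqueness, so $t_1/2\le T<\infty$. By Lemma~\ref{local}, mass concentrates at time $t_1$, so $T=t_1/2$.

Part 3) is now proved. Part 1) follows from Lemma~\ref{local} and dominated convergence. For $0<s<1$, part 2) follows from Proposition~\ref{lower}, applied at a point where $N_j$ is minimal, and from Hardy's inequality
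\[
\int_{|z-z_0|<1}|z-z_0|^{-2s}|f|^2\le C\|f\|_{H^s(T^2)}^2.
\]
For $s\ge1$ we use $\|u\|_{H^{1/2}}\le\|u\|_{L^2}^{1-1/(2s)}\|u\|_{H^s}^{1/(2s)}$ and the conservation of mass. \qed

\medskip

\textbf{Step 6. Proof of Theorem~\ref{thm2}.} We transform a constant solution, and choose the triple so that the second case of Lemma~\ref{stair} occurs with $d'=n$. The singularity will be at $(0,0)$, approached from $t<0$. The main point is to make the whole mass concentrate at one scale. We put
\[
\lambda=|t|^{\sigma_n},\qquad\varrho=|z|+\lambda.
\]

\textbf{The profile.} For $n\ge1$ and $1\le l,m\le n$, define
\[
X_{lm}(\zeta)=\frac{\zeta^{2l+2m-1}}{(2l-1)!\,(2m-1)!\,(2l+2m-1)},\qquad Y_{lm}=\big(b+(-1)^l\eta\,\jj\big)\,\delta_{l+m,n+1}.
\]

\begin{lem}\label{profile}
There exist $b\in\C$ and $\eta>0$ such that $X(\zeta)+Y$ is invertible for all $\zeta\in\C$.
\end{lem}

\begin{proof}
Let $|b|=1$, $J=(\delta_{l+m,n+1})$, $X_1=X(1)$ and $\mathsf D=\diag(\zeta^{2l})$. For $\eta=0$ and $\zeta\neq0$,
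\[
X(\zeta)+bJ=\zeta^{-1}\mathsf D\,\big(X_1+b\zeta^{-2n-1}J\big)\,\mathsf D.
\]
By Cauchy's formula all minors of $X_1$ are positive. The same is then true of $(JX_1)^2=(JX_1J)X_1$. A matrix with positive minors has simple positive eigenvalues \cite{GK}, so $JX_1$ has simple real nonzero eigenvalues. It follows that $\det(X(\zeta)+bJ)$ has only simple zeros, and they are different from $0$.

At such a zero $\zeta_0$, the kernel of this symmetric matrix is spanned by $v=\mathsf D^{-1}e$, where $e$ is a real eigenvector of $JX_1$. Since $X_1$ is positive definite, $\sum e_le_{n+1-l}\ne0$. Near $(\zeta,\eta)=(\zeta_0,0)$, the invertibility of $X+Y$ is decided by an $\Hq$-valued Schur complement, equal to
\[
c(\zeta-\zeta_0)+c'\eta\,\jj+O(|\zeta-\zeta_0|^2+\eta^2).
\]
Here $c\in\C$ is nonzero because the zero is simple, and
\[
c'=\sum_l(-1)^lv_l\bar v_{n+1-l}=\bar\zeta_0^{\,-2n-2}\sum_le_le_{n+1-l}\big(-\bar\zeta_0^{\,2}/\zeta_0^2\big)^l.
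\]
The last sum is a nonzero polynomial in $-\bar\zeta_0^{\,2}/\zeta_0^2$, and $\zeta_0$ rotates with $b$. So we can choose $b$ such that $c'\ne0$ at every zero. The Schur complements then vanish only at the points $(\zeta_0,0)$. Away from the zeros, including near infinity, invertibility persists for small $\eta$.
\end{proof}

\textbf{Periodic triples.} Let $r$ be a large integer and
\[
\Xi=\Big\{\frac{g}{1+i}:\ g\in\Z[i],\ |g|^2=65^r\Big\}\subset\frac{1+i}2+\Z[i].
\]
The elements $\xi=\xi_1+i\xi_2$ of $\Xi$ have a common modulus $\rho$. We write $\kappa=\xi/\rho$ and $\xi\cdot z=\xi_1x+\xi_2y$. The potential $M=-\rho^2\bar z/4+(i\rho/2)\jj$ has $U=\rho\jj$ and $B=0$, and (\ref{lax}), (\ref{laxs}) have the solutions
\[
\Psi_\xi=(1-\jj\kappa)\,e^{i\xi\cdot z-\xi_1\xi_2t},\qquad\Phi_\xi=e^{i\xi\cdot z+\xi_1\xi_2t}\,(1+\kappa\jj).
\]
Fix a subset $\Xi'=-\Xi'$ of $\Xi$ with $4n+4$ elements. We take the components of $\Phi$ in the left complex span of the $\Phi_\xi$ with $\xi\in\Xi'$. We take those of $\Psi$ in the right complex span of the $\Psi_\xi$ with $\xi\notin\Xi'$. Both spans are $\Hq$-vector spaces, because multiplication by $\jj$ exchanges $\xi$ and $-\xi$. The frequencies of $\omega(\Phi,\Psi)$ are nonzero elements of $\Z[i]$. Hence its primitive $\Omega$ with $\Omega(0,0)=0$ is periodic, and so is $p=\Psi\Omega^{-1}\Phi$.

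We call $(\partial^l\Psi(0,0))_{0\le l\le2n+1}$ the \emph{jet} of $\Psi$. Up to constant factors, the complex coordinates of the jet of $\Psi_\xi$ are the powers $\kappa^l$ with $-2n-1\le l\le2n+2$. By Vandermonde's formula, we can prescribe the jets of the components of $\Psi$ arbitrarily. The same holds for $\Phi$, with $\partial$ acting from the right. As in Lemma~\ref{local}, if $\partial^l\Psi(0,0)=0$ for $l<b$, then
\begin{equation}\label{jet}
\Psi=h_b\,\partial^b\Psi(0,0)+O(\var^{b+1}).
\end{equation}

\begin{lem}\label{generic}
Let $r$ be large in terms of $n$. Suppose that $\Phi$ has $d$ components, independent over $\Hq$, and that the jets of $\Psi_1,\dots,\Psi_d$ are given. Then $\Psi$ can be chosen so that $\Omega(0,z)$ is invertible for all $z\ne0$ in $T^2$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the space of admissible components $\psi$ with zero jet. It suffices to show that, for each $z\ne0$ in $T^2$, the map $\psi\mapsto\int_0^z\omega(\Phi,\psi)|_{t=0}$ from $\mathcal V$ to $\Hq^d$ is onto. Indeed, adding an element of $\mathcal V^d$ to $\Psi$ then makes $\Omega(0,z)$ a submersion on $\mathcal V^d\times(T^2\setminus\{0\})$. The non invertible quaternionic matrices form a finite union of submanifolds of real codimension at least $4$. So the bad elements of $\mathcal V^d$ form a set of measure zero.

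Suppose that the map is not onto for some $z$. Then there is a nonzero $\varphi=\sum_{\xi'\in\Xi'}c_{\xi'}\Phi_{\xi'}$ such that $\int_0^z\omega(\varphi,\psi)=0$ for all $\psi\in\mathcal V$. The complex part of $\int_0^z\omega(\varphi,\Psi_\xi)$ is $e^{i\xi\cdot z}S_z(\kappa)-S_0(\kappa)$, where
\[
S_z(\kappa)=\frac2{i\rho}\sum_{\xi'\in\Xi'}c_{\xi'}\,e^{i\xi'\cdot z}\frac{\kappa\kappa'}{\kappa+\kappa'}\not\equiv0.
\]
A linear form which vanishes on $\mathcal V$ is a combination of the coordinates of the jet. Hence there is a rational function $f$ of degree at most $C_n$ such that
\begin{equation}\label{rat}
e^{i\xi\cdot z}=f(\kappa)\quad\text{for all $\xi\in\Xi$, with at most $C_n$ exceptions}.
\end{equation}
Here $C_n$ depends only on $n$.

Let $\vartheta=(3+4i)/5$, so that $5\vartheta+5\bar\vartheta=6$. The number of $\xi\in\Xi$ such that $\vartheta\xi$ and $\bar\vartheta\xi$ are in $\Xi$ tends to infinity with $r$. For large $r$, (\ref{rat}) therefore forces the identity
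\[
f(\vartheta\kappa)^5f(\bar\vartheta\kappa)^5=f(\kappa)^6.
\]
Since $\vartheta$ is not a root of unity, $f$ has no zero or pole in $\C\setminus\{0\}$: otherwise consider the last one along an orbit of multiplication by $\vartheta$. So $f$ is a monomial, and comparing degrees shows that it is constant.

For each of the four Gaussian primes dividing $65$, there are $r+1$ classes $\{\pm g,\pm ig\}$ with $|g|^2=65^r$ which it does not divide. One of these classes contains no exception to (\ref{rat}). The differences of the corresponding $\xi$ generate the additive group $g\Z[i]$. The four numbers $g$ so obtained have no common prime factor. Thus $e^{i\mu\cdot z}=1$ for all $\mu\in\Z[i]$, which means $z=0$ in $T^2$.
\end{proof}

\textbf{Choice of the jets.} Let $n\ge1$ and $d=n$. By (\ref{jet}) we can require
\[
\Psi_m=h_{2m-1}(t,z)+O(\var^{2m}),\qquad\Phi_l=h_{2l-1}(-t,z)+O(\var^{2l}).
\]
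The derivatives of order $2m$ of $\Psi_m$, and of order $2l$ of $\Phi_l$, are still free. We make the triangular change of basis
\[
\hat\Psi_m=\sum_{e<m}\Psi_{m-e}\frac{(-it)^e}{e!},\qquad\hat\Phi_l=\sum_{e<l}\frac{(it)^e}{e!}\Phi_{l-e},
\]
and transform $\Omega$ into $\hat\Omega$ accordingly. This leaves $p$ unchanged, and
\begin{equation}\label{hat}
\hat\Psi_m=\frac{z^{2m-1}}{(2m-1)!}+O(\var^{2m}),\qquad\hat\Phi_l=\frac{z^{2l-1}}{(2l-1)!}+O(\var^{2l}).
\end{equation}
Put $C_{lm}(t)=\hat\Omega_{lm}(t,0)$, and complete this array by
\[
C_{0m}(t)=-\hat\Psi_m(t,0),\qquad C_{l0}(t)=-\hat\Phi_l(t,0).
\]
At $z=0$ we have $\hat\Psi_m=O(t^m)$ and $\partial_x\hat\Psi_m=\delta_{m1}+O(t^m)$, and similarly for $\hat\Phi_l$. The formula for $\Omega_t$ then gives
\[
\dot C_{lm}=iC_{l-1,m}-C_{l,m-1}\,i+O(t^{l+m}),\qquad1\le l,m\le n.
\]
Consequently
\begin{equation}\label{rec}
C_{lm}=c_{lm}\frac{t^{l+m}}{(l+m)!}+O(t^{l+m+1}),\qquad c_{lm}=ic_{l-1,m}-c_{l,m-1}\,i\quad(l,m\ge1).
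\end{equation}
By (\ref{jet}), $c_{0m}$ equals $-i^m\partial^{2m}\Psi_m(0,0)$ plus a function of the free derivatives of $\Psi_1,\dots,\Psi_{m-1}$. So the boundary values $c_{0m}$, and likewise $c_{l0}$, can be chosen freely.

We choose them so that
\[
c_{lm}=(-1)^{n+1}(n+1)!\,Y_{lm}\qquad\text{for }l+m=n+1,
\]
with $Y$ as in Lemma~\ref{profile}. This is possible because (\ref{rec}) can be solved backwards. Each antidiagonal is obtained from the next one by solving a bidiagonal system with one more unknown than equations. Since $i$ commutes with $b$ and anticommutes with $\jj$, we have $iY_{l-1,m}=Y_{l,m-1}\,i$ for $l+m=n+2$. Therefore $c_{lm}=0$ whenever $l+m\ge n+2$.

\medskip

\textbf{Estimates.} Let $\delta=1/(n+1)$, so that $|t|=\lambda^{2-\delta}\le\varrho^{2-\delta}$. For $e\le n$ we have $|t|^e\le\varrho^{2e-1+\delta}$, and for $e\le2n$ we have $|t|^{e+1}\le\varrho^{2e}$. Also $|t|^{n+1}=\lambda^{2n+1}$. So the errors in (\ref{hat}) are $O(\varrho^{2m-1+\delta})$ and $O(\varrho^{2l-1+\delta})$. Integrating in $z$ and using (\ref{rec}), we obtain for $t<0$ and small $\varrho$
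\begin{equation}\label{final}
\hat\Omega_{lm}=X_{lm}(z)+\lambda^{2n+1}Y_{lm}+O(\varrho^{2l+2m-1+\delta}).
\end{equation}
By Lemma~\ref{profile} and the invertibility of $X_1$, the matrices $X(z/\varrho)+(\lambda/\varrho)^{2n+1}Y$ stay in a compact set of invertible matrices. Hence $\hat\Omega$ is invertible and $|(\hat\Omega^{-1})_{ml}|\le C\varrho^{1-2l-2m}$. Taylor's formula gives $|\nabla^e\hat\Psi_m|+|\nabla^e\hat\Phi_m|\le C_e\varrho^{2m-1-e}$ for the spatial derivatives. We conclude that
\begin{equation}\label{sym}
|\nabla^ep|\le C_e\,\varrho^{-1-e},\qquad e\ge0.
\end{equation}
For $n=0$, we take $d=1$ and $\Psi(0,0)=\Phi(0,0)=1$, and choose $\partial\Psi(0,0)$ so that $\Omega_t(0,0)=-\jj$. Then $\Omega=z+\lambda\jj+O(\varrho^2)$, and (\ref{sym}) holds again.

We now fix $\Psi$ by Lemma~\ref{generic}. For small $t<0$, the matrix $\Omega$ is invertible on the whole torus, with uniform bounds away from $z=0$. By Lemma~\ref{darboux} and (\ref{utoq}), $M^\#$ defines a smooth periodic solution of (\ref{ds}). By Lemma~\ref{local} it blows up at $t=0$, at the single point $0$. By (\ref{N}), $N=\sum_{l\le n}(4l-1)=n(2n+1)$ if $n\ge1$, and $N=1$ if $n=0$.

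Estimate (\ref{sym}) gives $\|q^\#(t)\|_{H^e}\le C\lambda^{-e}$ for all integers $e\ge1$. Interpolating with the conserved mass gives the upper bound of Theorem~\ref{thm2} for all $s>0$. The lower bound is (\ref{rate}). Finally, by (\ref{hat}), (\ref{final}) and their analogues for $n=0$, the function $\lambda p(t,\lambda\zeta)$ converges locally uniformly to a smooth rational function, which equals $N/\zeta+O(|\zeta|^{-2})$ at infinity. By (\ref{mass}) and Stokes' formula, the limit of $\lambda q^\#(t,\lambda\zeta)$ has mass $\pi N$. A translation in time completes the proof. \qed

\end{document}
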